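\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem*{Not}{Notation}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\begin{document}

\title[Unstable $K$-theory and finite index subgroups]
{Unstable $K$-theory of solvable groups and of groups without
property $(\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

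\begin{abstract}
Let $G$ be a finitely generated group without property $(\tau)$, for
example an infinite solvable group, and let $\Lambda$ be any ring. We
prove that the unstable and stable $K$-theory of $\Lambda G$ agree in
the limit over the subgroups of finite index, in all positive degrees
and for every size of matrix. No hypothesis on stable rank is needed.
When $G$ is also residually finite, we prove the corresponding
cancellation theorem for projective $\Z G$-modules. Thus every
finitely generated projective module over the integral group ring of a
finitely generated solvable linear group is free over a subgroup of
finite index. As an application, two finite $2$-complexes with the
same residually finite fundamental group without property $(\tau)$,
and the same Euler characteristic, have homotopy equivalent finite
covers.
\end{abstract}

\keywords{solvable group, unstable $K$-theory, homological stability,
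cancellation, property $(\tau)$, $2$-complex}
\subjclass{Primary: 19B14; Secondary: 19A13, 19B28, 57K20}

\maketitle

\section{Introduction} \label{Sintro}

Farrell and Linnell \cite{FL} showed that $\Wh(G)$ and
$\tilde K_0(\Z G)$ vanish when $G$ is a torsion-free virtually
solvable linear group, and Wegner \cite{Wegner} went on to prove the
Farrell--Jones conjecture for all virtually solvable groups. These are
stable theorems. They describe a module after free summands have been
added to it, and a matrix after it has been enlarged. To classify the
modules, matrices or spaces themselves one has to undo the
stabilization, and in general this cannot be done. Every nonabelian
poly-$\Z$ group has stably free modules which are not free
\cite{Artamonov,Stafford85}, and there are groups with such modules in
every rank \cite{Nicholson}. The standard positive results
\cite{Bass,vdK} apply only above the stable rank of the ring.

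We shall show that for a large class of groups, all of these unstable
phenomena disappear on subgroups of finite index. Let $\cN$ be the set
of normal subgroups of finite index in $G$. A subset $A$ of $G$ will
be called \emph{periodic} if it is a union of cosets of some
$H\in\cN$, and then $\mu(A)$ will denote the proportion of the cosets
of $H$ which lie in $A$.

\begin{Def}
A group $G$ with finite generating set $T$ has \emph{property
$(\tau)$} if there is $\kappa>0$ such that
$\max_{g\in T}\mu(gA\mathbin{\triangle}A)\ge\kappa\mu(A)$ for every
periodic $A$ with $\mu(A)\le 1/2$.
\end{Def}

This says that the Cayley graphs of the finite quotients of $G$ are
expanders; see \cite{Lubotzky}. The property fails if $G$ is infinite,
amenable and residually finite. It also fails if a subgroup of finite
index maps onto $\Z$. So it fails for infinite finitely generated
solvable groups, nontrivial free groups, infinite surface groups, knot
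groups and nontrivial right-angled Artin groups.

Let $\Lambda$ be a ring with identity, and let modules be right
modules. For $H\in\cN$ the $\Lambda H$-module $\Lambda G$ is free of
rank $[G:H]$. Set
\[
S_H=\End_{\Lambda H}(\Lambda G)\cong M_{[G:H]}(\Lambda H),
\qquad S=\bigcup_{H\in\cN}S_H .
\]
Thus $\GL_n(S)$ is the union of the groups $\GL_{n[G:H]}(\Lambda H)$
under restriction of scalars, and $K_q(S)$ is the direct limit of the
groups $K_q(\Lambda H)$ under transfer. As usual $E_m$ denotes the
group generated by the elementary $m$ by $m$ matrices. Our main result
is the following.

\begin{Thm} \label{T1}
Let $G$ be a finitely generated group without property $(\tau)$, let
$\Lambda$ be any ring, and let $n\ge1$.
\begin{enumerate}[\normalfont(i)]
\item The map $\GL_n(S)\to K_1(S)$ is onto. Its kernel is perfect, and
is the union of the groups $E_{n[G:H]}(\Lambda H)$ for $H\in\cN$.
\item For every $q\ge0$, stabilization induces an isomorphism
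\[
\varinjlim_{H\in\cN}H_q\bigl(\GL_{n[G:H]}(\Lambda H);\Z\bigr)
\longrightarrow
\varinjlim_{H\in\cN}H_q\bigl(\GL(\Lambda H);\Z\bigr).
\]
Moreover $B\GL_n(S)^+\to B\GL(S)^+$ is a homotopy equivalence.
\end{enumerate}
\end{Thm}

Even the case $n=1$ therefore sees all of the higher $K$-theory. Since
$\Lambda$ is arbitrary, the rings $\Lambda H$ may have infinite stable
rank. In degree zero we shall prove

\begin{Thm} \label{T2}
Let $G$ be a finitely generated residually finite group without
property $(\tau)$, and let $P,Q$ be finitely generated projective
$\Z G$-modules with $P\oplus\Z G^s\cong Q\oplus\Z G^s$ for some $s$.
Then $P\cong Q$ as $\Z H$-modules for some $H\in\cN$.
\end{Thm}

Together these give an unstable form of \cite[theorem 1.1]{FL}.

\begin{Cor} \label{C1}
Let $G$ be a finitely generated virtually solvable subgroup of
$\GL_m(\mathbb{C})$.
\begin{enumerate}[\normalfont(i)]
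\item Every finitely generated projective $\Z G$-module is free over
some subgroup of finite index.
\item Every invertible matrix over $\Z G$ becomes, on restriction to
some subgroup $H$ of finite index, a product of elementary matrices
and a diagonal matrix with entries in $\pm H$.
\end{enumerate}
\end{Cor}

The homotopy classification of finite $2$-complexes is another problem
which is easy stably and hard unstably; see \cite{Dunwoody,Nicholson}.
Up to finite covers it has the following answer.

\begin{Thm} \label{T3}
Let $G$ be a residually finite group without property $(\tau)$, and
let $X,Y$ be finite connected $2$-complexes with fundamental group
$G$. If $\chi(X)=\chi(Y)$, then for some $H\in\cN$ the covers of $X$
and $Y$ with fundamental group $H$ are homotopy equivalent.
\end{Thm}

The converse is clear, so the Euler characteristic is a complete
invariant up to such covers. The theorem applies in particular to the
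exotic $2$-complexes of \cite{Dunwoody,Nicholson} whose fundamental
groups are free products of trefoil groups. It has a consequence for
Wall's $D(2)$ problem, which we give in Section \ref{Scomplexes}.

Let us say what is not proved. We establish no new case of the
Farrell--Jones conjecture, and the subgroup $H$ always depends on the
object considered. The hypothesis on $G$ cannot simply be omitted,
because the trivial group has property $(\tau)$ and then $S=\Lambda$.
We do not know whether the theorems hold for infinite residually
finite groups with property $(\tau)$, such as $\mathrm{SL}_3(\Z)$.

For polycyclic-by-finite $G$ and $\Lambda=\Z$, results of this kind
follow from the stable range theorems \cite{Stafford77,vdK,Hambleton},
since the stable rank of $\Z H$ stays bounded as $[G:H]$ grows. Our
argument is different. On a subgroup of finite index a stabilizing
summand breaks into many pieces, and we move them a few at a time.
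Reusing a stabilizing summand is the idea behind Lam's theorem on
multiples of stably free modules \cite{Lam}, and a spatial version of
it appears in the removal of ancillas from quantum circuits by
Freedman, Haah and Hastings \cite{FHH}. The relation between property
$(\tau)$ and the width of finite Cayley graphs comes from Lackenby
\cite{Lackenby}. The closest analogues of Theorem \ref{T1} known to us
are the stability theorems of Szymik and Wahl \cite{SW} and of Li
\cite{Li}, for Higman--Thompson groups and topological full groups.
Like them, we use Quillen's method of letting the group act on a
highly connected complex.

Section \ref{Sprelim} fixes notation. In Section \ref{Sframes} we
construct a contractible poset, and Sections \ref{ST1} and \ref{ST2}
use it to prove Theorems \ref{T1} and \ref{T2}. Section
\ref{Scomplexes} treats $2$-complexes. The failure of property
$(\tau)$ enters only through Lemma \ref{Lsweep}, which is proved in
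the appendix, Section \ref{Sappendix}.

\section{The ring $S$ and related required results} \label{Sprelim}

From now on $G$ is finitely generated and does not have property
$(\tau)$. We regard $\Lambda G$ as a subring of $S$, acting by left
multiplication. For periodic $B\subseteq G$, let $1_B\in S$ be the
projection of $\Lambda G$ onto the span of $B$. Then
$g1_Bg^{-1}=1_{gB}$. An element of $S_H$ is determined by its values
on coset representatives, so it is a finite sum of terms
$\lambda g1_{xH}$ with $\lambda\in\Lambda$ and $g,x\in G$.

\begin{Not}
A subset $U$ of $G\times\mathbb{N}$ is \emph{periodic} if it is a
finite union $\bigcup_iB_i\times\{i\}$ with each $B_i$ periodic, and
then $\mu(U)=\sum_i\mu(B_i)$. If $B\subseteq G$, we abbreviate
$U\cap(B\times\mathbb{N})$ and $U\setminus(B\times\mathbb{N})$ to
$U\cap B$ and $U\setminus B$. Let $\T$ be the set of values of $\mu$.
Thus $\T$ consists of the numbers $k/[G:H]$ with $k\ge0$ and
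$H\in\cN$. If $t\in\T$ and $t\le\mu(U)$, then $U$ has a periodic
subset of measure $t$.

Let $\cA$ be an additive category in which idempotents split, and let
$\Sigma$ be an object of $\cA$ with $\End(\Sigma)=S$. We need two
cases: the module $S$ in the category of $S$-modules, and the complex
$S[d]$ concentrated in degree $d$ in the derived category of $S$. For
$U$ as above, $\Sigma_U$ is the direct sum of the images of the
idempotents $1_{B_i}$. If $U'\subseteq U$, then
$\Sigma_U=\Sigma_{U'}\oplus\Sigma_{U\setminus U'}$.
\end{Not}

\begin{Lem} \label{Lbasic}
Let $U,V\subseteq G\times\mathbb{N}$ be periodic.
\begin{enumerate}[\normalfont(i)]
\item If $\mu(U)=\mu(V)$, then $\Sigma_U\cong\Sigma_V$.
\item For each morphism $a\colon\Sigma_U\to\Sigma_V$ there is a finite
set $F\subseteq G$ such that the component
$\Sigma_{U\cap B}\to\Sigma_{V\setminus FB}$ of $a$ is zero for every
periodic $B\subseteq G$.
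\end{enumerate}
\end{Lem}
\begin{proof}
For suitable $H$, the sets $U$ and $V$ in (i) are made up of the same
number of cosets of $H$, and the idempotents $1_{xH}$ are all
conjugate. In (ii), $a$ is a finite matrix over $S$, and we take for
$F$ the set of group elements $g$ occurring in its entries.
\end{proof}

In the situation of (ii) we say that $F$ \emph{supports} $a$. By (i)
we may write $\Sigma^t$ for any $\Sigma_U$ with $\mu(U)=t$. An object
of $\cA$ is \emph{positive} if it has $\Sigma^t$ as a direct summand
for some $t>0$.

\begin{Lem} \label{Lsweep}
Let $F\subseteq G$ be finite with $1\in F$, and let $\delta>0$. Then
there are periodic sets
\[
\emptyset=B_0\subseteq B_1\subseteq\dots\subseteq B_m=G
\]
such that $\mu(FB_{j+1}\setminus B_j)\le\delta$ for $0\le j<m$.
In particular $\T$ contains arbitrarily small positive numbers.
\end{Lem}
\begin{proof}
See Section \ref{Sappendix}.
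\end{proof}

\section{The poset of frames} \label{Sframes}

\begin{Def}
Let $N$ be an object of $\cA$ and let $U$ be periodic. A \emph{frame}
in $N$ over $U$ is a morphism $e\colon\Sigma_U\to N$ together with a
morphism $e^*\colon N\to\Sigma_U$ such that $e^*e=1$. Its
\emph{complement} is $C(e)=\ker e^*$, so that
$N\cong C(e)\oplus\Sigma_U$.
\end{Def}

A frame $e$ over $U$ restricts to a frame $e|U'$ over any periodic
$U'\subseteq U$, and
\begin{equation} \label{Erestrict}
C(e|U')\cong C(e)\oplus\Sigma_{U\setminus U'}.
\end{equation}
Frames $e,f$ over disjoint sets are \emph{orthogonal} if $e^*f=0$ and
$f^*e=0$. They then combine to give a frame $e\sqcup f$ over the
union.

Let $W$ be a nonempty periodic set and let $\epsilon>0$. Define
$\cP(N,W,\epsilon)$ to be the set of frames in $N$ which have positive
complement and are defined over some $U\subseteq W$ with
$\mu(W\setminus U)<\epsilon$. Write $e'\le e$ if $e'$ is a restriction
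of $e$. Topological statements about a poset refer to its order
complex.

\begin{Prop} \label{Pcontract}
If $N$ has a frame over $W$, then $\cP(N,W,\epsilon)$ is contractible.
\end{Prop}
\begin{proof}
Set $\cP=\cP(N,W,\epsilon)$ and let $f$ be a frame over $W$. Removing
a small nonempty periodic set from $W$ and using \eqref{Erestrict}, we
see that $\cP$ is nonempty. It will suffice to show that the inclusion
of any finite nonempty subposet $K$ in $\cP$ is null-homotopic.

Let $U_e$ be the set over which $e\in K$ is defined. Choose a finite
set $F=F^{-1}$ containing $1$ which supports $e^*f$ and $f^*e$ for all
$e\in K$. Choose $n$ with $W\subseteq G\times\{1,\dots,n\}$, and then
$\delta>0$ such that
\[
\mu(W\setminus U_e)+2n\delta<\epsilon\quad\text{for all }e\in K.
\]
Let $B_0,\dots,B_m$ be given by Lemma \ref{Lsweep}. Finally choose a
periodic $Z\subseteq G$ with $W\cap Z\ne\emptyset$ and
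$\mu(FZ)\le\delta$, and set $U_e^\circ=U_e\setminus FZ$.

For $e\in K$ and periodic sets $B\subseteq B'\subseteq G$, define
\[
e[B,B']=f|(U_e^\circ\cap B)\ \sqcup\ e|(U_e^\circ\setminus FB').
\]
The two frames on the right are orthogonal, because $F$ is symmetric
and supports $e^*f$ and $f^*e$. For the same reason $f|(W\cap Z)$ is
orthogonal to $e[B,B']$, so $e[B,B']$ has positive complement. It is
defined over $U_e^\circ\setminus(FB'\setminus B)$, and hence lies in
$\cP$ whenever $\mu(FB'\setminus B)\le\delta$. In that case
$e\mapsto e[B,B']$ is an order-preserving map $K\to\cP$.

This applies when $(B,B')$ is $(B_j,B_j)$ or $(B_j,B_{j+1})$, and we
have
\[
e[B_j,B_j]\ \ge\ e[B_j,B_{j+1}]\ \le\ e[B_{j+1},B_{j+1}].
\]
At the two ends,
\[
e\ge e|U_e^\circ=e[B_0,B_0]
\quad\text{and}\quad
e[B_m,B_m]=f|U_e^\circ\le f|(W\setminus FZ).
\]
Comparable order-preserving maps are homotopic. Hence the inclusion
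$K\to\cP$ is homotopic to the constant map with value
$f|(W\setminus FZ)$, which belongs to $\cP$.
\end{proof}

Connectedness alone already gives cancellation.

\begin{Prop} \label{Pcancel}
Let $X,Y$ be positive objects of $\cA$. If
$X\oplus\Sigma^s\cong Y\oplus\Sigma^s$ for some $s\in\T$, then
$X\cong Y$.
\end{Prop}
\begin{proof}
Write $X\cong X_0\oplus\Sigma^t$ and $Y\cong Y_0\oplus\Sigma^t$ with
the same $t>0$, and choose $W$ with $\mu(W)=s+t$. Then
$N=X_0\oplus\Sigma_W$ has frames $e,f$ over $W$ with complements
$X_0,Y_0$. For a frame $g$ over $U\subseteq W$ with
$\mu(W\setminus U)<t$, set
\[
D(g)=C(g)\oplus\Sigma^{\,t-\mu(W\setminus U)}.
\]
By \eqref{Erestrict}, the isomorphism class of $D(g)$ does not change
when $g$ is restricted. Both $e$ and $f$ have restrictions in the
connected poset $\cP(N,W,t)$. Therefore
$X\cong D(e)\cong D(f)\cong Y$.
\end{proof}

\section{Proof of Theorem \ref{T1}} \label{ST1}

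In this section $\cA$ is the category of $S$-modules and $\Sigma=S$.
For periodic $Y\subseteq G\times\mathbb{N}$, let
$\Gamma(Y)=\Aut(\Sigma_Y)$ and let $\Gamma'(Y)$ be its commutator
subgroup. If $Y_1\subseteq Y$, then $\Gamma(Y_1)$ is a subgroup of
$\Gamma(Y)$, acting as the identity on $\Sigma_{Y\setminus Y_1}$. Note
that $\Gamma(G\times\{1,\dots,n\})=\GL_n(S)$. Homology will have
integer coefficients.

Suppose $Y$ is the disjoint union of nonempty periodic sets $Y_0$ and
$W$, and let $\epsilon>0$. The group $\Gamma(Y)$ acts on
$\cP=\cP(\Sigma_Y,W,\epsilon)$ by
$\gamma(e,e^*)=(\gamma e,e^*\gamma^{-1})$. Let $\cV$ be the poset of
periodic sets $V\subseteq W$ with $\mu(V)<\epsilon$. For $V\in\cV$,
the inclusion of and projection onto $\Sigma_{W\setminus V}$ form a
frame $f_V\in\cP$ with complement $\Sigma_{Y_0\cup V}$.

\begin{Lem} \label{Lorbits}
Each simplex of $\cP$ lies in the $\Gamma(Y)$-orbit of exactly one
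simplex $f_{V_0}>\dots>f_{V_p}$, where
$V_0\subsetneq\dots\subsetneq V_p$ is a chain in $\cV$. The stabilizer
of this simplex is $\Gamma(Y_0\cup V_0)$.
\end{Lem}
\begin{proof}
Let $e\in\cP$ be defined over $W\setminus V$. Then $C(e)$ and
$C(f_V)$ are positive, and each becomes $\Sigma_Y$ on adding
$\Sigma_{W\setminus V}$. They are isomorphic by Proposition
\ref{Pcancel}, so some element of $\Gamma(Y)$ takes $f_V$ to $e$.

A simplex is determined by its largest frame together with the sets
over which its frames are defined, and the action preserves these
sets. This proves the first statement. An automorphism fixes $f_{V_0}$
if and only if it is the identity on $\Sigma_{W\setminus V_0}$ and
preserves $\Sigma_{Y_0\cup V_0}$, which proves the second.
\end{proof}

\begin{Prop} \label{Pstable}
If $Y_1\subseteq Y$ are nonempty periodic sets, then the inclusions
$\Gamma(Y_1)\to\Gamma(Y)$ and $\Gamma'(Y_1)\to\Gamma'(Y)$ induce
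isomorphisms on homology in all degrees.
\end{Prop}
\begin{proof}
We run one argument twice, first with $\Delta=\Gamma$ and then with
$\Delta=\Gamma'$. On the second occasion we already know that
$\Gamma(Y_1)\to\Gamma(Y)$ is an isomorphism on $H_1$, and so
\begin{equation} \label{Eabel}
\Gamma(Y)=\Gamma'(Y)\Gamma(Y_1),\qquad
\Gamma'(Y)\cap\Gamma(Y_1)=\Gamma'(Y_1)
\end{equation}
for all nonempty $Y_1\subseteq Y$. Hence on both occasions Lemma
\ref{Lorbits} holds with $\Delta$ in place of $\Gamma$.

We use induction on the degree $q$, the case $q=0$ being clear. Let
$Y_0$, $W$ and $\epsilon$ be as above. Since $\cP$ is contractible,
the spectral sequence of the action \cite[VII.7]{Brown} takes the form
\[
E^1_{p,j}=\bigoplus_{V_0\subsetneq\dots\subsetneq V_p}
H_j\bigl(\Delta(Y_0\cup V_0)\bigr)\ \Longrightarrow\
H_{p+j}\bigl(\Delta(Y)\bigr).
\]
For $j<q$, the inductive hypothesis identifies row $j$ with the chain
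complex of $\cV$ with constant coefficients $H_j(\Delta(Y))$. The
poset $\cV$ has the least element $\emptyset$, so $E^2_{p,j}=0$ when
$p>0$ and $j<q$. It follows that $E^2_{0,q}\to H_q(\Delta(Y))$ is an
isomorphism. In other words
\begin{equation} \label{Ecolim}
\colim_{V\in\cV}H_q\bigl(\Delta(Y_0\cup V)\bigr)
\ \cong\ H_q\bigl(\Delta(Y)\bigr),
\end{equation}
where the colimit is over the poset $\cV$, which need not be directed.

Next we claim that conjugation by $\Gamma(Y)$ acts trivially on
$H_q(\Delta(Y))$ for every nonempty $Y$. This is standard when
$\Delta=\Gamma$. When $\Delta=\Gamma'$, decompose $Y$ as $Y_0\cup W$
and take $\epsilon\le\mu(W)$. By \eqref{Ecolim}, the group
$H_q(\Gamma'(Y))$ is generated by the images of the groups
$H_q(\Gamma'(Y_0\cup V))$. Such an image is fixed by $\Gamma'(Y)$, and
also by $\Gamma(W\setminus V)$, which centralizes
$\Gamma'(Y_0\cup V)$. As $W\setminus V$ is nonempty, the claim follows
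from \eqref{Eabel}.

By the claim and Lemma \ref{Lbasic}(i), the groups $H_q(\Delta(Y))$
with $\mu(Y)=t>0$ are canonically isomorphic. Call this common group
$h(t)$. For $0<t\le u$ in $\T$, any inclusion $Y_1\subseteq Y$ with
$\mu(Y_1)=t$ and $\mu(Y)=u$ induces a map
\[
i_{t,u}\colon h(t)\longrightarrow h(u).
\]
This does not depend on the inclusion, as one sees by applying Lemma
\ref{Lbasic}(i) separately to $Y_1$ and to $Y\setminus Y_1$. Clearly
$i_{u,v}i_{t,u}=i_{t,v}$.

Now let $0<b<c$ in $\T$, and choose $a\in\T$ with $0<a<b$. Apply
\eqref{Ecolim} with $\mu(Y_0)=a$, $\mu(Y)=c$ and $\epsilon=b-a$. Each
term of the colimit is a group $h(t)$ with $a\le t<b$, and its map to
$h(c)$ factors through $i_{b,c}$. So $i_{b,c}$ is onto. This holds for
all pairs $b<c$, and in particular $i_{a,b}$ is onto.

The maps $i_{t,b}$ are compatible with the maps in the colimit. They
therefore define a homomorphism $\rho\colon h(c)\to h(b)$, and the
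term $V=\emptyset$ gives
\[
\rho\,i_{b,c}\,i_{a,b}=\rho\,i_{a,c}=i_{a,b}.
\]
Since $i_{a,b}$ is onto, $\rho\,i_{b,c}=1$. Thus $i_{b,c}$ is also
injective, and the induction is complete.
\end{proof}

It remains to identify the commutator subgroup.

\begin{Lem} \label{Lelementary}
The commutator subgroup of $\GL_n(S)$ is
$\bigcup_{H\in\cN}E_{n[G:H]}(\Lambda H)$.
\end{Lem}
\begin{proof}
Set $Y=G\times\{1,\dots,n\}$, and call a periodic subset of $Y$
\emph{small} if its measure is at most $n/4$. The union in the
statement is the subgroup $E$ of $\Gamma(Y)$ generated by the elements
$1+a$, where $a\colon\Sigma_{U'}\to\Sigma_U$ and $U,U'$ are disjoint
periodic subsets of $Y$. Subdividing $U$ and $U'$, we may use only
generators for which both are small.

Choose $Y_0$ and $\epsilon$ with $\mu(Y_0)+\epsilon\le n/4$. The poset
$\cP$ is connected, and by Lemma \ref{Lorbits} the frames $f_V$ span a
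strict fundamental domain. So $\Gamma(Y)$ is generated by their
stabilizers, and hence by the groups $\Gamma(T)$ with $T$ small.

Let $T$ be small and let $1+a$ be a generator of $E$ as above. Choose
$U''\subseteq Y\setminus(T\cup U\cup U')$ with $\mu(U'')=\mu(U')$. Let
$c\colon\Sigma_{U'}\to\Sigma_{U''}$ be an isomorphism and set
$b=ac^{-1}$. Then $1+a=[1+b,1+c]$, which shows that
$E\subseteq\Gamma'(Y)$. For $\gamma\in\Gamma(T)$ we have
\[
\gamma(1+b)\gamma^{-1}=1+\gamma b,\qquad
\gamma(1+c)\gamma^{-1}=1+c\gamma^{-1}.
\]
Here $\gamma b$ maps $\Sigma_{U''}$ to $\Sigma_{U\cup T}$, and
$c\gamma^{-1}$ maps $\Sigma_{U'\cup T}$ to $\Sigma_{U''}$. So both
conjugates lie in $E$, and we deduce that $E$ is normal in
$\Gamma(Y)$.

If $T$ and $T'$ are small, then the complement of $T\cup T'$ in $Y$
contains a set of the same measure as $T\cup T'$. Whitehead's lemma
now shows that $\Gamma'(T\cup T')\subseteq E$. Thus $\Gamma(Y)/E$ is
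generated by commuting elements, and $\Gamma'(Y)\subseteq E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Homology commutes with directed unions. By Proposition \ref{Pstable},
the inclusion $\GL_n(S)\to\GL(S)$ is therefore a homology isomorphism,
and so is the inclusion of commutator subgroups $\GL_n(S)'\to E(S)$.
In degree one this says that $\GL_n(S)/\GL_n(S)'\cong K_1(S)$ and that
$\GL_n(S)'$ is perfect. With Lemma \ref{Lelementary} we obtain (i).

We have $\GL_n(S_H)=\GL_{n[G:H]}(\Lambda H)$ and
$\GL(S_H)=\GL(\Lambda H)$, which gives the first part of (ii). Finally
the map of plus constructions is an isomorphism on fundamental groups
and on the homology of the universal covers, and so is a homotopy
equivalence.
\end{proof}

\section{Proof of Theorem \ref{T2}} \label{ST2}

In this section $\Lambda=\Z$ and $G$ is residually finite. For later
use we work with complexes. Fix $d\ge0$, let $\cA$ be the derived
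category of $S$, and let $\Sigma=S[d]$. By a \emph{$d$-complex} we mean
a chain complex of finitely generated projective $\Z G$-modules
concentrated in degrees $0,\dots,d$.

\begin{Lem} \label{Lpositive}
If $C$ is a $d$-complex with $H_d(C)\ne0$, then $C\otimes_{\Z G}S$ is
positive.
\end{Lem}
\begin{proof}
Embed $C_d$ as a direct summand of a free $\Z G$-module $L$. The
quotient of $L$ by $H_d(C)=\ker(C_d\to C_{d-1})$ is torsion-free. So
$H_d(C)$ contains an element $z$ whose coordinates in the standard
$\Z$-basis of $L$ have greatest common divisor $1$. Choose a
homomorphism $\ell\colon L\to\Z$ with $\ell(z)=1$ which vanishes on
all but finitely many basis elements, and define
\[
\phi(x)=\sum_{g\in G}\ell(xg^{-1})g .
\]
This is a $\Z G$-homomorphism $L\to\Z G$, and the coefficient of $1$
in $\phi(z)$ is $1$. Now $z$ and $\phi$ give chain maps
$\Z G[d]\to C\to\Z G[d]$ whose composite is multiplication by
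$\phi(z)$.

Choose $H\in\cN$ containing no nontrivial element of the support of
$\phi(z)$. Since $1_Hg1_H=0$ for $g\notin H$, we have
$1_H\phi(z)1_H=1_H$ in $S$. Hence $\Sigma^{1/[G:H]}$ is a direct
summand of $C\otimes_{\Z G}S$.
\end{proof}

\begin{Prop} \label{Pchain}
Let $C,D$ be $d$-complexes such that $C\oplus\Z G^s[d]$ and
$D\oplus\Z G^s[d]$ are chain homotopy equivalent. Then $C$ and $D$ are
chain homotopy equivalent over $\Z H$ for some $H\in\cN$.
\end{Prop}
\begin{proof}
First suppose $H_d(C)=0$. Then $H_d(D)\oplus\Z G^s\cong\Z G^s$, and so
$H_d(D)=0$ by Kaplansky's theorem that one-sided inverses of square
matrices over $\Z G$ are two-sided \cite{Kaplansky}. The component
$C\to D$ of the given equivalence is then a homology isomorphism, and
we may take $H=G$. The case $H_d(D)=0$ is symmetric.

Otherwise Lemma \ref{Lpositive} and Proposition \ref{Pcancel} show
that $C\otimes_{\Z G}S$ and $D\otimes_{\Z G}S$ are isomorphic in
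$\cA$. Being bounded complexes of projective modules, they are chain
homotopy equivalent. The chain maps and homotopies involve only
finitely many elements of $S$, so they are defined over some $S_H$.
Tensoring with the $(S_H,\Z H)$-bimodule $\Z G$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
This is the case $d=0$ of Proposition \ref{Pchain}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
If the group is finite, use the trivial subgroup. Otherwise, by
Selberg's lemma, we may pass to a subgroup of finite index and assume
that $G$ is infinite and torsion-free. Then $G$ is residually finite
by Malcev's theorem. It has a subgroup of finite index mapping onto
$\Z$, so it does not have property $(\tau)$. Also $\Wh(G)=0$ and
$\tilde K_0(\Z G)=0$, by \cite[theorem 1.1]{FL} and the remarks
following it.

Thus every finitely generated projective $\Z G$-module is stably free,
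and (i) follows from Theorem \ref{T2}. Every invertible matrix is the
product of a matrix with trivial class in $K_1(\Z G)$ and a diagonal
matrix with entries in $\pm G$. By Theorem \ref{T1}(i), the first
factor is a product of elementary matrices over some $\Z H$. The
second becomes a monomial matrix with nonzero entries in $\pm H$, and
such a matrix has the form required in (ii).
\end{proof}

\begin{Rem}
The same proof applies to any torsion-free, finitely generated,
residually finite group without property $(\tau)$ for which $\Wh$ and
$\tilde K_0$ vanish. In higher degrees, let $G$ be an infinite
torsion-free finitely generated solvable group and let $\Lambda=\Z$.
Theorem \ref{T1} gives $\pi_qB\GL_n(S)^+=\varinjlim_HK_q(\Z H)$ for
all $n,q\ge1$. By \cite{Wegner}, each term of this limit is the $q$th
homology group of $BH$ with coefficients in the $K$-theory spectrum of
$\Z$.
\end{Rem}

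\section{Application to $2$-complexes} \label{Scomplexes}

A finite connected CW-complex $Y$ is a \emph{$D(2)$ complex} if
$H^j(Y;M)=0$ for all $j\ge3$ and all local coefficient systems $M$.
The chain complex of its universal cover is then chain homotopy
equivalent to a complex $D_2\to D_1\to D_0$ of finitely generated
stably free modules \cite{Wall}. Every finite connected $2$-complex is
a $D(2)$ complex, so Theorem \ref{T3} is contained in the next result.
We write $X_H$ for the cover of $X$ with fundamental group $H$.

\begin{Thm} \label{T4}
Let $G$ be residually finite and without property $(\tau)$. Let $X$ be
a finite connected $2$-complex and let $Y$ be a $D(2)$ complex, both
with fundamental group $G$. If $\chi(X)=\chi(Y)$, then
$X_H\simeq Y_H$ for some $H\in\cN$.
\end{Thm}
\begin{proof}
Let $C=C_*(\tilde X)$ and let $D\simeq C_*(\tilde Y)$ be as above.
Both are partial projective resolutions of $\Z$, so there is a chain
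map $C\to D$ inducing the identity on $H_0$. Its cone has no homology
below degree $2$. The second homology of the cone is therefore
finitely generated, and it is the cokernel of $H_2(C)\to H_2(D)$.
Hence for some $s$ the map extends to a chain map
$C\oplus\Z G^s[2]\to D$ which is onto on $H_2$.

The cone of this new map has homology only in its top degree $3$. That
homology $K$ is thus finitely generated and stably free, and after
increasing $s$ we may assume that it is free. Since $H^3(D;K)=0$, the
resulting triangle splits, and
\[
C\oplus\Z G^s[2]\simeq D\oplus K[2].
\]
As $\chi(X)=\chi(Y)$, the rank of $K$ is $s$. Proposition \ref{Pchain}
now gives $H\in\cN$ and a $\Z H$-chain homotopy equivalence
$\beta\colon C_*(\tilde X)\to C_*(\tilde Y)$. Changing its sign if
necessary, we may assume that $\beta$ is the identity on $H_0=\Z$.

Because $X_H$ is $2$-dimensional, there is a cellular map
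$f\colon X_H\to Y_H$ inducing the identity on $H$. Since $\tilde Y$ is
simply connected, $\beta-f_*$ is chain homotopic to a map which is
zero in degrees $0$ and $1$. Such a map assigns to each $2$-cell of
$X_H$ an element of $H_2(\tilde Y)=\pi_2(Y_H)$. Alter $f$ on each
$2$-cell by the corresponding element. The new map induces the same
map as $\beta$ on the homology of the universal covers, so it is a
homotopy equivalence.
\end{proof}

Wall's $D(2)$ problem asked whether every $D(2)$ complex is homotopy
equivalent to a finite $2$-complex. Counterexamples have recently been
given in \cite{OpenAI,Ivanov}. Recall that $G$ is \emph{efficient} if
it has a finite presentation whose $2$-complex has Euler
characteristic $1-b_1(G)+r$, where $r$ is the least number of
generators of $H_2(G)$. Groups with a finite aspherical $2$-complex
are efficient.

\begin{Cor} \label{CD2}
Let $G$ be efficient, residually finite and without property $(\tau)$.
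Then every $D(2)$ complex with fundamental group $G$ has a finite
cover which is homotopy equivalent to a finite $2$-complex.
\end{Cor}
\begin{proof}
If $Y$ is such a complex, then $H_2(Y)$ is free abelian and maps onto
$H_2(G)$, so $\chi(Y)\ge1-b_1(G)+r$. Wedging $2$-spheres onto the
complex of an efficient presentation, we obtain a $2$-complex $X$ with
$\chi(X)=\chi(Y)$. Now apply Theorem \ref{T4}.
\end{proof}

\section{Appendix} \label{Sappendix}

Here we prove Lemma \ref{Lsweep}. It is close to results on
asymptotically invariant sets due to Jones and Schmidt \cite{JS} and
to Ab\'ert and Elek \cite{AE}. We give a direct argument, which
intersects random translates of one almost invariant set.

\begin{proof}[Proof of Lemma \ref{Lsweep}]
Enlarging $F$, we may assume that it is symmetric and generates $G$.
Choose a positive integer $k$ with $\sqrt{3/k}+3/k\le\delta$, and then
$\eta>0$ with
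\[
|F|(3k^2+1)\eta\le1/k .
\]
Note that $\eta\le1/(3k)$. Since $G$ does not have property $(\tau)$,
there are a finite quotient $Q$ of $G$ and a nonempty set
$A\subseteq Q$ such that $\alpha=|A|/|Q|\le1/2$ and
$|gA\mathbin{\triangle}A|\le\eta|A|$ for all $g\in F$. We identify
subsets of $Q$ with their inverse images in $G$.

Define a right-invariant pseudometric on $Q$ by
\[
d(x,y)=|A^{-1}x\mathbin{\triangle}A^{-1}y|\,/\,|A| .
\]
Then $d(x,gx)\le\eta$ for $g\in F$. The average of $d(1,y)$ over
$y\in Q$ is $2(1-\alpha)\ge1$, so $d(1,y)\ge1$ for some $y$. Join $1$
to $y$ by a path whose steps have the form $x\mapsto gx$ with
$g\in F$. Along this path we find points $y_0,\dots,y_{k-1}$ with
\[
i/k\le d(1,y_i)<i/k+\eta .
\]
The open balls of radius $1/(3k)$ about these points are disjoint. By
invariance all balls of this radius have the same size, so each of
them has measure at most $1/k$.

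Set $M=\lceil3k^2/\alpha\rceil$, and choose $z_1,\dots,z_M$ in $Q$
uniformly and independently. Partition $Q$ by putting $x$ and $y$ in
the same part when they belong to exactly the same sets $Az_i$. A
single set $Az_i$ contains just one of $x,y$ with probability
$\alpha d(x,y)$. So if $d(x,y)\ge1/(3k)$, the probability that $x$ and
$y$ lie in the same part is at most
\[
\bigl(1-\alpha/(3k)\bigr)^M\le e^{-k}\le1/k .
\]
Combining this with the bound on balls, we see that the expected value
of $\sum_P\mu(P)^2$, summed over the parts $P$, is at most $2/k$.

Let $D$ be the set of $x\in Q$ for which $Fx$ is not contained in a
single part. For $g\in F$, the points $x$ and $gx$ are separated with
probability at most $M\alpha\eta\le(3k^2+1)\eta$. So the expected
value of $\mu(D)$ is at most $1/k$. Consequently there is a choice of
the $z_i$ for which
\[
\sum_P\mu(P)^2+\mu(D)\le3/k .
\]
For this choice each part has measure at most $\sqrt{3/k}$, and
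$\mu(D)\le3/k$.

List the parts as $P_1,\dots,P_m$, and set $B_j=P_1\cup\dots\cup P_j$.
Since $F$ is symmetric and contains $1$, every point of
$FB_{j+1}\setminus B_{j+1}$ lies in $D$. Therefore
\[
\mu(FB_{j+1}\setminus B_j)\le\mu(P_{j+1})+\mu(D)\le\delta .
\]
Finally $0<\mu(P_1)\le\delta$, which gives the last statement of the
lemma.
\end{proof}

\end{document}
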